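\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\Ac{\mathcal{A}}
\def\Xc{\mathcal{X}}
\def\Hc{\mathcal{H}}
\def\CC{\mathbb{C}}
\def\EE{\mathbb{E}}
\def\RR{\mathbb{R}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\newcommand{\NL}{\mathbf{NL}}
\newcommand{\pure}{\mathsf{pure}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\SMod}{\operatorname{SMod}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fH}{\mathfrak{H}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
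\newtheorem{conjecture}{Conjecture}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}{Corollary}[introthm]

\title{Symplectic Noether--Lefschetz cycles in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the loci in $\Ac_g$ of principally polarized abelian varieties with an abelian subvariety of dimension $h$. Any collection of symplectic cusp forms on general linear groups, of total size $2h$ and suitable weights, determines a Hecke eigenspace in the pure cohomology of $\Ac_g$ of degree $2h(g-h)$. For every $h<g/2$, we show that each of these eigenspaces is a line spanned by a combination of such loci. This gives new cases of the Hodge and Tate conjectures on $\Ac_g$, and likewise on powers of the universal abelian variety. The case $h=1$ proves a conjecture of Garc\'ia, Greer and Iribar L\'opez.
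\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Abelian subvarieties}
Write $\Ac_g=[\fH_g/\Sp_{2g}(\ZZ)]$ for the moduli stack of $g$-dimensional principally polarized abelian varieties over $\CC$, and $\lambda_i$ for the Chern classes of its Hodge bundle $\EE_g$. Polynomials in the $\lambda_i$ are called \emph{tautological}. All cohomology groups have complex coefficients.

Fix $1\le h\le g/2$. The abelian varieties that contain an abelian subvariety of dimension $h$ fill out countably many irreducible closed substacks of $\Ac_g$, each of codimension $h(g-h)$. We call them the \emph{Noether--Lefschetz cycles of rank $h$}, and denote the span of their classes by
$$
\NL_{g,h}\subset H^{2h(g-h)}(\Ac_g)\,.
$$
The basic example comes from the product map
$$
i:\Ac_h\times\Ac_{g-h}\longrightarrow\Ac_g\,,\qquad [\Ac_h\times\Ac_{g-h}]=i_*(1)\,.
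$$
Like all algebraic classes, these lie in the pure cohomology $H^i_{\pure}(\Ac_g)=W_iH^i(\Ac_g)$. The question addressed here is which pure classes they account for.

In rank one, Garc\'ia, Greer and Iribar L\'opez \cite{GGI} proved that the Noether--Lefschetz classes are the Fourier coefficients of a modular form of weight $2g$; another proof is due to Yao \cite{Yao}. Hence $\dim\NL_{g,1}$ is at most the dimension of the space $\Mod_{2g}$ of such forms for $\SL_2(\ZZ)$. The following is \cite[Conjecture 2]{GGI}.

\begin{conjecture}\label{conj:GGI}
For $g\ge2$ we have $\dim\NL_{g,1}=\dim\Mod_{2g}$, and $H^{2g-2}_{\pure}(\Ac_g)$ is spanned by $\NL_{g,1}$ and the tautological classes.
\end{conjecture}

It is proved in \cite{GGI} for $g\le7$, for $g=12$, and for even $g$ between $16$ and $6000$, using the verified cases of Maeda's conjecture. We prove a theorem in every rank that contains Conjecture \ref{conj:GGI} as its first case.

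\subsection{The cohomology of $\Ac_g$}
In higher rank, elliptic modular forms give way to the following objects. A \emph{symplectic eigenform of rank $m$} is a cuspidal automorphic representation $\tau$ of $\operatorname{PGL}_{2m}$ over $\QQ$ such that:
\begin{itemize}
\item $\tau$ is unramified at every prime, and $L(s,\tau,\wedge^2)$ has a pole at $s=1$;
\item the infinitesimal character of $\tau$ consists of $2m$ distinct elements of $\frac12+\ZZ$.
\end{itemize}
Such a $\tau$ is self-dual. The $m$ positive entries of its infinitesimal character are its \emph{weights}. We write $c_p(\tau)$ for its Satake parameter at $p$, and normalize $L(s,\tau)$ to have center $s=\frac12$. A symplectic eigenform of rank $1$ and weight $a$ is the same as a normalized eigenform in the space $\SMod_{2a+1}$ of cusp forms for $\SL_2(\ZZ)$.

For $0\le k\le g/2$, let $\Psi_{g,k}$ be the set of unordered formal sums
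\begin{equation}\label{eq:psi}
\psi=\tau_1[2]\oplus\dots\oplus\tau_r[2]\oplus[2n+1]\,,\qquad n=g-2k\,,
\end{equation}
where the $\tau_j$ are symplectic eigenforms whose weights, taken together, are the $k$ numbers
$$
g-\tfrac12\,,\quad g-\tfrac52\,,\quad\dots\,,\quad g-2k+\tfrac32\,.
$$
The ranks of the $\tau_j$ are arbitrary, and their weights may interlace in any way. These are the Arthur parameters that generalize the parameter of a Saito--Kurokawa lift. For example, when $g\geq 4$,
$$
|\Psi_{g,0}|=1\,,\quad |\Psi_{g,1}|=\dim\SMod_{2g}\,,\quad
|\Psi_{g,2}|=\dim\SMod_{2g}\cdot\dim\SMod_{2g-4}+\dim S_{2g-6,4}\,.
$$
Here $S_{j,w}$ is the space of cusp forms of weight $\Sym^j\otimes\det^w$ for $\Sp_4(\ZZ)$; see \cite[Chapter 9]{CL}.

The Hecke algebra $\Hc_g$ of the pair $\Sp_{2g}(\ZZ)\subset\Sp_{2g}(\QQ)$ acts on $H^*(\Ac_g)$. The sum \eqref{eq:psi} defines a character of $\Hc_g$, whose Satake parameter in $\operatorname{SO}_{2g+1}(\CC)$ at $p$ is
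\begin{equation}\label{eq:satake}
\bigoplus_{j=1}^r\Big(p^{1/2}c_p(\tau_j)\oplus p^{-1/2}c_p(\tau_j)\Big)\oplus\operatorname{diag}(p^n,p^{n-1},\dots,p^{-n})\,.
\end{equation}
Distinct parameters give distinct characters \cite{JS81}. A subscript $\psi$ denotes the corresponding generalized eigenspace, or the component of a class in it.

For $\psi\in\Psi_{g,h}$, Arthur's classification allows $H^*_{\pure}(\Ac_g)_\psi$ to begin in degree $2h(g-h)$, where a class is expected to be of Tate type. Our main result supplies the algebraic cycle.

\begin{introthm}\label{thm:main}
Let $1\le h<g/2$ and $\psi\in\Psi_{g,h}$. Then $H^{2h(g-h)}_{\pure}(\Ac_g)_\psi$ is one-dimensional, and it is spanned by $[\Ac_h\times\Ac_{g-h}]_\psi$. Consequently,
$$
\bigoplus_{\psi\in\Psi_{g,h}}H^{2h(g-h)}_{\pure}(\Ac_g)_\psi\ \subset\ \NL_{g,h}\,.
$$
If $h=g/2$, the same holds for those $\psi$ with $L(\frac12,\tau_j)\neq0$ for all $j$.
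\end{introthm}

The Noether--Lefschetz cycles are defined over $\QQ$, so the Hodge and Tate conjectures hold for these eigenspaces. The first example with $h=2$ lies in $H^{24}(\Ac_8)$, and comes from the cusp forms of weights $16$ and $12$. Taking $h=1$, we obtain:

\begin{introcor}\label{cor:GGI}
Conjecture \ref{conj:GGI} is true for every $g\ge2$.
\end{introcor}

Theorem \ref{thm:main} is a symplectic counterpart of the results of \cite{BMM,BLMM} on orthogonal Shimura varieties. Those results treat all Hodge classes in codimension below roughly a third of the dimension. Ours treats specified eigenspaces, in codimensions that go up to $\lfloor g^2/4\rfloor$, asymptotically half of $\dim\Ac_g$.

\subsection{Product loci}
A product locus also sees all the parameters of smaller rank.

\begin{introthm}\label{thm:products}
Let $1\le h<g/2$. Then $[\Ac_h\times\Ac_{g-h}]_\psi\ne0$ for every $0\le k\le h$ and every $\psi\in\Psi_{g,k}$. In particular,
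\begin{equation}\label{eq:bound}
\dim\NL_{g,h}\ \ge\ \sum_{k=0}^h|\Psi_{g,k}|\,.
\end{equation}
\end{introthm}

The class $[\Ac_1\times\Ac_{g-1}]$ was known to be non-tautological for $g=6$, $g=12$ and even $g\ge16$ \cite{COP,IL}. Theorem \ref{thm:products} gives:

\begin{introcor}\label{cor:nontaut}
If $g=6$ or $g\ge8$, then $[\Ac_h\times\Ac_{g-h}]$ is not tautological for any $1\le h<g/2$.
\end{introcor}

The proof also controls multiplication by tautological classes.

\begin{introcor}\label{cor:lambda}
The algebraic classes
$$
\lambda_1^{e_1}\cdots\lambda_{g-2k-1}^{e_{g-2k-1}}\cdot[\Ac_k\times\Ac_{g-k}]_\psi\,,\qquad 0\le k<g/2\,,\quad\psi\in\Psi_{g,k}\,,\quad e_i\in\{0,1\}\,,
$$
are linearly independent in $H^*(\Ac_g)$.
\end{introcor}

\subsection{The universal abelian variety}
The weights in \eqref{eq:psi} can be freed by allowing coefficients. Given integers $\mu=(\mu_1\ge\dots\ge\mu_k\ge0)$, let $V_\mu$ be the irreducible representation of $\Sp_{2g}$ of highest weight
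$$
(\mu_1,\mu_1,\mu_2,\mu_2,\dots,\mu_k,\mu_k,0,\dots,0)\,.
$$
If $\Xc_g^s$ is the $s$-th fiber power of the universal abelian variety and $|\mu|=\sum\mu_i$, then $H^i(\Ac_g,V_\mu)$ is a direct summand of $H^{i+2|\mu|}(\Xc_g^{\mu_1})$. Its pure part is the subspace of weight $i+2|\mu|$. Define $\Psi_{g,k}(\mu)$ in the same way as $\Psi_{g,k}$, but with the weights
\begin{equation}\label{eq:weights}
a_i=\mu_i+g-2i+\tfrac32\,,\qquad i=1,\dots,k\,.
\end{equation}

\begin{introthm}\label{thm:coeff}
Let $1\le h<g/2$ and $\psi\in\Psi_{g,h}(\mu)$. Then $H^{2h(g-h)}_{\pure}(\Ac_g,V_\mu)_\psi$ is one-dimensional. It is spanned by a linear combination of algebraic cycles on $\Xc_g^{\mu_1}$ lying over Noether--Lefschetz cycles of rank $h$.
\end{introthm}

Thus every symplectic eigenform of rank $h$ whose weights are at least $\frac52$, and at least $2$ apart, is realized by an algebraic class on a power of $\Xc_{2h+1}$. For instance, every eigenform in $S_{j,w}$ with $j,w\ge4$ is realized on a power of $\Xc_5$.

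Two problems are left open. We do not prove the modularity conjecture in the Chow ring, \cite[Conjecture 1]{GGI}. We also say nothing about parameters of other shapes, such as those with a summand $\tau[4]$. So for $h\ge2$ we claim neither the Hodge conjecture for all of $H^{2h(g-h)}(\Ac_g)$, nor equality in \eqref{eq:bound}.

\subsection{Organization of the paper}
We restrict the class of a product locus to a face of the Borel--Serre boundary. One K\"unneth component of the restriction turns out to be a product of modular symbols for the groups $\GL_{2m}$. These symbols compute the values $L(g-2h+\frac12,\tau_j)$, which cannot vanish when $2h<g$.

This method has several antecedents. Periods of residual Eisenstein series over a product of two symplectic groups are reduced to linear periods in \cite{GRS}; see also \cite{LO,PWZ}. Our boundary formula is a cohomological analogue of that reduction. Rohlfs and Speh \cite{RS} showed that residual classes survive in their lowest degree, and Funke and Millson \cite{FM} computed boundary values of special classes for orthogonal groups. Yao \cite{Yao} uses the Borel--Serre boundary of $\Ac_g$ to prove modularity. The main new steps here are Propositions \ref{prop:nil} and \ref{prop:boundary}.

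In \S\ref{sec:notation} we define the cycles with coefficients and recall what is needed about modular symbols. In \S\ref{sec:proof} we compute the boundary value and prove Theorem \ref{thm:products}, without using Arthur's classification. That classification enters in \S\ref{sec:arthur}, where it bounds the eigenspaces in Theorems \ref{thm:main} and \ref{thm:coeff} from above. The corollaries are deduced in \S\ref{sec:geometry}.

\section{Notation and first remarks}\label{sec:notation}

\subsection{Splittings}
Let $\Lambda=\ZZ^{2g}$ with its standard symplectic form $\omega$, and put $G=\Sp(\Lambda)$ and $\Gamma=G(\ZZ)$. We regard a point of $\fH_g$ as a complex structure $J$ on $\Lambda_\RR$ compatible with $\omega$, or equivalently as the Euclidean norm $\|y\|^2=\omega(y,Jy)$. By convention, $\Ac_0$ is a point.

A \emph{splitting of rank $h$} is an $\omega$-orthogonal decomposition $\Lambda=\Lambda^+\oplus\Lambda^-$ with $\Lambda^+$ of rank $2h$. We identify it with the involution $\theta\in\Gamma$ that acts by $\pm1$ on $\Lambda^\pm$. The splittings of rank $h$ form a single conjugacy class in $\Gamma$. Their fixed loci $\fH_g^\theta\cong\fH_h\times\fH_{g-h}$ form a locally finite family, and the quotient of their disjoint union by $\Gamma$ is $\Ac_h\times\Ac_{g-h}$.

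Let $\mu=(\mu_1,\dots,\mu_k)$ with $k\le h$, and set $\mu_{k+1}=0$. We realize $V_\mu$ as the irreducible constituent of largest highest weight in
$$
T_\mu=\bigotimes_{i=1}^k\big(\wedge^{2i}\Lambda_\CC^*\big)^{\otimes(\mu_i-\mu_{i+1})}\,,
$$
where it occurs once. A splitting $\theta$ gives the alternating form
$$
\omega_\theta(y,z)=\omega(y^+,z^+)=\tfrac12\,\omega(y,z+\theta z)\,.
$$
Let $v_\theta\in V_\mu$ be the $G$-equivariant projection of $\bigotimes_i(\omega_\theta^{\wedge i})^{\otimes(\mu_i-\mu_{i+1})}\in T_\mu$. It is fixed by $G^\theta\cong\Sp_{2h}\times\Sp_{2g-2h}$, so it defines a flat section of $V_\mu$ over $\Ac_h\times\Ac_{g-h}$. We put
$$
\mathsf P_{h,\mu}=i_*(v_\theta)\in H^{2h(g-h)}(\Ac_g,V_\mu)\,.
$$
On $\fH_g$, this class is represented by the locally finite cycle $\sum_\theta[\fH_g^\theta]\otimes v_\theta$. For $\mu=0$ it is $[\Ac_h\times\Ac_{g-h}]$.

\begin{lemma}\label{lem:algebraic}
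For any character $\psi$ of $\Hc_g$, the class $(\mathsf P_{h,\mu})_\psi$ is a linear combination of algebraic cycles on $\Xc_g^{\mu_1}$ lying over Noether--Lefschetz cycles of rank $h$. In particular it is pure, and for $\mu=0$ it lies in $\NL_{g,h}$.
\end{lemma}

\begin{proof}
The algebra $\Hc_g$ is commutative and the cohomology is finite-dimensional. So the projection onto a generalized eigenspace is given by an element of $\Hc_g$.

A Hecke translate of $\mathsf P_{h,\mu}$ is a combination of classes of the same form, attached to orthogonal decompositions of $\Lambda_\QQ$ with summands of dimensions $2h$ and $2g-2h$. The coefficient of such a class is an invariant of $\Sp_{2h}\times\Sp_{2g-2h}$ in the cohomology of a fiber of $\Xc_g^{\mu_1}$. By the first fundamental theorem of invariant theory, it is a polynomial in invariants of degree $2$. Those are spanned by the classes of symmetric divisors coming from the polarizations of the two isogeny factors.
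\end{proof}

\subsection{The tautological component}
The character of $\Hc_n$ attached to the parameter $[2n+1]$ sends a correspondence to its degree. Multiplication by $\lambda_i$ commutes with $\Hc_n$, so the tautological classes on $\Ac_n$ are eigenvectors for this character.

\begin{lemma}\label{lem:taut}
If $a+b=n$, then $[\Ac_a\times\Ac_b]_{[2n+1]}\ne0$. Moreover, the square-free monomials in $\lambda_1,\dots,\lambda_{n-1}$ are linearly independent in $H^*(\Ac_n)$.
\end{lemma}

\begin{proof}
We may assume $n\ge1$. The class $\lambda_n$ vanishes on the boundary divisors of a toroidal compactification \cite{CMOP}. So for a tautological class $Q$, the number
$$
\epsilon_Q(Z)=\int_{\overline Z}\lambda_nQ
$$
depends only on the class of the cycle $Z$ in $H^*(\Ac_n)$. The second assertion follows, because the square-free monomials are a basis of the tautological ring, on which this pairing is perfect \cite{vdG,CMOP}.

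By \cite{Mum}, $\epsilon_Q(Z)$ is the integral over $Z$ of an $\Sp_{2n}(\RR)$-invariant form. Hence $\epsilon_Q(TZ)=\deg(T)\epsilon_Q(Z)$ for $T\in\Hc_n$. For $Q=\lambda_1^{e}$ with $e=\binom a2+\binom b2$, we find
$$
\epsilon_Q(\Ac_a\times\Ac_b)=\binom{e}{\binom a2}\int_{\overline\Ac_a}\lambda_a\lambda_1^{\binom a2}\cdot\int_{\overline\Ac_b}\lambda_b\lambda_1^{\binom b2}\,,
$$
which is nonzero by \cite{vdG}. This proves the first assertion.
\end{proof}

\subsection{Modular symbols}
Let $X_{2m}$ be the space of Euclidean norms on $\RR^{2m}$ for which $\ZZ^{2m}$ has covolume one. Let $X_{m,m}\subset X_{2m}$ be the locus where the two summands of $\RR^m\oplus\RR^m$ are orthogonal. It has dimension $m^2+m-1$ and codimension $m^2$, and the map of oriented orbifolds
$$
Z_m=\big(\SL_m(\ZZ)\times\SL_m(\ZZ)\big)\backslash X_{m,m}\longrightarrow B_m=\SL_{2m}(\ZZ)\backslash X_{2m}
$$
is proper.

Let $\tau$ be a symplectic eigenform of rank $m$. Let $E_\tau$ be the irreducible algebraic representation of $\GL_{2m}$ with the same infinitesimal character. It is self-dual, and the center acts trivially on it.

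\begin{theorem}[Friedberg--Jacquet, Ash--Ginzburg, Grobner--Raghuram, Sun]\label{thm:FJ}
Let $t\ge0$ be an integer smaller than every weight of $\tau$.
\begin{itemize}
\item[(a)] Up to scalars, there is exactly one nonzero linear form $\ell_{\tau,t}$ on $E_\tau$ such that
$$
\ell_{\tau,t}(\gamma e)=\Big(\frac{\det\gamma_+}{\det\gamma_-}\Big)^t\ell_{\tau,t}(e)\qquad\text{for all }\gamma=(\gamma_+,\gamma_-)\in\GL_m\times\GL_m\,.
$$
\item[(b)] If $L(\frac12+t,\tau)\ne0$, there is a Hecke eigenclass $\beta\in H^{m^2+m-1}_c(B_m,E_\tau)$, with the eigenvalues of $\tau$, such that $\int_{Z_m}\ell_{\tau,t}(\beta)\ne0$.
\end{itemize}
\end{theorem}

This statement combines the following results. The pole of the exterior square $L$-function gives $\tau$ a Shalika model \cite{JS90}. The integral of a cusp form over $\GL_m\times\GL_m$ is then an Euler product, to which the spherical vector at $p$ contributes $L(s,\tau_p)$ \cite{FJ}. Part (a), and the identification of the integral at a critical point with the pairing in (b), are in \cite[\S6]{GR}, following \cite{AG}. The remaining archimedean factor is nonzero by \cite{Sun}. The top cuspidal cohomology of $B_m$ contains two lines belonging to $\tau$, distinguished by a sign at infinity, and $\beta$ is taken on the line prescribed by the parity of $t$.

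We define the \emph{modular symbol} $\mathsf M_{\tau,t}\in H^{m^2}(B_m,E_\tau^*)$ by Poincar\'e duality:
$$
\int_{B_m}\mathsf M_{\tau,t}\wedge\beta=\int_{Z_m}\ell_{\tau,t}(\beta)\qquad\text{for all }\beta\in H^{m^2+m-1}_c(B_m,E_\tau)\,.
$$
Since $\tau$ is self-dual, part (b) says that $\mathsf M_{\tau,t}$ has a nonzero component in the generalized eigenspace of $\tau$ whenever $L(\frac12+t,\tau)\ne0$.

\section{Proof of Theorem \ref{thm:products}}\label{sec:proof}

The aim of this section is the following more general statement.

\begin{theorem}\label{thm:nonvanishing}
Let $1\le h\le g/2$ and $0\le k\le h$, and let $\psi\in\Psi_{g,k}(\mu)$. If $L(g-2h+\frac12,\tau_j)\ne0$ for all $j$, then $(\mathsf P_{h,\mu})_\psi\ne0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:products}]
If $2h<g$, then $g-2h+\frac12>1$. The Euler product of $L(s,\tau_j)$ converges absolutely at that point \cite{JS81}, so Theorem \ref{thm:nonvanishing} applies with $\mu=0$. The resulting components lie in distinct eigenspaces, and they belong to $\NL_{g,h}$ by Lemma \ref{lem:algebraic}. This gives \eqref{eq:bound}.
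\end{proof}

The case $k=0$ of Theorem \ref{thm:nonvanishing} is Lemma \ref{lem:taut}, so we assume $k\ge1$. Put
$$
V=V_\mu\,,\qquad n=g-2k\,,\qquad t=g-2h\,.
$$
Let $m_j$ be the rank of $\tau_j$, and let $\{1,\dots,k\}=I_1\sqcup\dots\sqcup I_r$ be the partition for which the weights of $\tau_j$ are the $a_i$ with $i\in I_j$. From \eqref{eq:weights} we get
\begin{equation}\label{eq:gaps}
a_i-a_{i+1}\ge2\,,\qquad a_k\ge n+\tfrac32>t\,.
\end{equation}
In particular, Theorem \ref{thm:FJ} applies to each pair $(\tau_j,t)$.

Choose a decomposition $\Lambda=U\oplus\Lambda_0\oplus U'$, where $U$ and $U'$ are isotropic of rank $2k$ and dual to each other, and $\Lambda_0$ is orthogonal to both. Fix a basis $e_1^\pm,\dots,e_k^\pm$ of $U$. Let $U_j$ be the span of the $e_i^\pm$ with $i\in I_j$, and let $U'=\bigoplus U_j'$ be the dual decomposition. The stabilizer of the flag $W_j=U_1\oplus\dots\oplus U_j$ is a parabolic subgroup $P=N\rtimes L$ of $G$, with
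$$
L=\GL(U_1)\times\dots\times\GL(U_r)\times\Sp(\Lambda_0)\,.
$$
Under the identification $\operatorname{Lie}(G_\CC)=\Sym^2\Lambda_\CC$, the Lie algebra $\fn$ of $N_\CC$ is the complexification of
\begin{equation}\label{eq:n}
\bigoplus_{j<l}(U_j\otimes U_l')\ \oplus\ (U\otimes\Lambda_0)\ \oplus\ \Sym^2U\,.
\end{equation}
The group $\GL(U_j)$ acts on $\det\fn$ by $\det^{2\rho_j}$, and \eqref{eq:n} shows that $2\rho_j$ is odd.

Finally, let $\theta_0\in L(\ZZ)$ be a splitting of rank $h$ with $\theta_0e_i^\pm=\pm e_i^\pm$. It restricts to a splitting of $\Lambda_0$ of rank $h-k$. Put $q=\dim(\fn/\fn^{\theta_0})$, and let $\nu\in\wedge^q\fn^*$ be a generator of $\wedge^q(\fn/\fn^{\theta_0})^*$.

\begin{proposition}\label{prop:nil}
There is an $L$-submodule $E\subset\wedge^q\fn\otimes V^*$ with the following properties.
\begin{itemize}
\item[(a)] Its elements are cycles for the Lie algebra homology of $\fn$ with coefficients in $V^*$.
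\item[(b)] It is isomorphic to $\bigotimes_j\big(E_{\tau_j}\otimes\det^{\rho_j-1/2}\big)$, with $\Sp(\Lambda_0)$ acting trivially.
\item[(c)] The restriction of $\nu\otimes v_{\theta_0}$ to $E$ is a nonzero multiple of $\ell_{\tau_1,t}\otimes\dots\otimes\ell_{\tau_r,t}$.
\end{itemize}
\end{proposition}

The module $E$ picks out a piece of the boundary cohomology, as follows. Let
$$
X=X_{2m_1}\times\dots\times X_{2m_r}\times\fH_n\,,
$$
whose points we view as tuples of norms on $U_1,\dots,U_r,\Lambda_0$. Given $x\in X$ and $s\in\RR_{>0}^r$, multiply the norm on $U_j$ by $s_j$, give $U_j'$ the dual norm, and take the orthogonal sum. This is a point $x_s\in\fH_g$. The horospherical coordinates
\begin{equation}\label{eq:horo}
N(\RR)\times X\times\RR_{>0}^r\stackrel{\sim}\longrightarrow\fH_g\,,\qquad(u,x,s)\mapsto u\cdot x_s
\end{equation}
are equivariant for $P(\ZZ)$, where $u_0l$ acts by $(u,x,s)\mapsto(u_0lul^{-1},lx,s)$. Set
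$$
\Gamma_L=\prod_j\SL(U_j)\times\Sp(\Lambda_0)\subset L(\ZZ)\,,\qquad\Gamma_P=N(\ZZ)\rtimes\Gamma_L\,.
$$
We obtain a bundle of compact nilmanifolds
$$
Y=\Gamma_P\backslash\big(N(\RR)\times X\big)\longrightarrow B=\Gamma_L\backslash X=B_{m_1}\times\dots\times B_{m_r}\times\Ac_n\,.
$$
For $R\ge1$, the choice $s=(R^{-r},\dots,R^{-2},R^{-1})$ in \eqref{eq:horo} defines a map $\iota_R:Y\to\Ac_g$. These maps are all homotopic.

The $V^*$-valued forms on $N(\RR)$ that are invariant under $N(\RR)$ make up the complex $\wedge^*\fn^*\otimes V^*$. Since $\fn$ is unimodular, contraction with a volume form turns cycles in $\wedge^q\fn\otimes V^*$ into cocycles of degree $\dim\fn-q$, and it commutes with $\Gamma_L$. By Proposition \ref{prop:nil}(a), a closed, compactly supported, $E$-valued form $\beta$ on $B$ therefore gives a closed, compactly supported, $V^*$-valued form $\widetilde\beta$ on $Y$. We define
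$$
\res:H^*(\Ac_g,V)\longrightarrow H^{*-q}(B,E^*)\,,\qquad\int_B\res(\alpha)\wedge\beta=\int_Y\iota_R^*\alpha\wedge\widetilde\beta\,.
$$
Up to normalization, $\res$ averages a form along the fibers of $Y\to B$, and restricts the resulting Lie algebra cochains to $E$.

\begin{proposition}\label{prop:boundary}
The K\"unneth component of $\res(\mathsf P_{h,\mu})$ that has degree $m_j^2$ on each factor $B_{m_j}$ is a nonzero multiple of
$$
\mathsf M_{\tau_1,t}\otimes\dots\otimes\mathsf M_{\tau_r,t}\otimes[\Ac_{h-k}\times\Ac_{g-h-k}]\,.
$$
\end{proposition}

Propositions \ref{prop:nil} and \ref{prop:boundary} are proved in \S\ref{s:nil} and \S\ref{s:boundary}. To apply them, we need to follow Hecke eigenvalues through $\res$. The spherical Hecke algebra of $L$ acts on $H^*(B,E^*)$, one factor at a time. Because of the twist in Proposition \ref{prop:nil}(b), the tensor product of the generalized eigenspaces of $\tau_1,\dots,\tau_r$ and $[2n+1]$ is the generalized eigenspace of the automorphic representation
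$$
\sigma=\tau_1|\det|^{\rho_1-1/2}\otimes\dots\otimes\tau_r|\det|^{\rho_r-1/2}\otimes\mathbf 1\,.
$$

\begin{lemma}\label{lem:hecke}
If $\res(\alpha)_\sigma\ne0$, then $\alpha_\psi\ne0$.
\end{lemma}

\begin{proof}
The space $Y$ is a finite cover of the Borel--Serre face of $P$. In the limit over all levels, restriction to the faces of type $P$ is $G(\mathbb A_f)$-equivariant. Its target is obtained from the cohomology of $L$ with coefficients in $H^*(\fn,V)$ by unnormalized parabolic induction \cite{Har}. Now take invariants under $G(\widehat\ZZ)$, and apply the $L$-equivariant map $H^q(\fn,V)\to E^*$. It follows that $\res$ intertwines $\Hc_g$ with the Hecke algebra of $L$ through the unnormalized Satake homomorphism.

Thus $\alpha$ has a nonzero component for the character by which $\Hc_g$ acts on the spherical vector in the unnormalized induction of $\sigma$. The square root of the modulus character of $P$ is $\prod_j|\det|^{\rho_j}$, so this is the normalized induction of
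$$
\tau_1|\det|^{-1/2}\otimes\dots\otimes\tau_r|\det|^{-1/2}\otimes\mathbf 1\,.
$$
Each $\tau_j$ is self-dual, so its Satake parameter is \eqref{eq:satake}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonvanishing}]
Hecke operators respect the K\"unneth decomposition. In the class of Proposition \ref{prop:boundary}, the factor $\mathsf M_{\tau_j,t}$ has a nonzero $\tau_j$-component by Theorem \ref{thm:FJ}. The last factor has a nonzero $[2n+1]$-component by Lemma \ref{lem:taut}. Hence $\res(\mathsf P_{h,\mu})_\sigma\ne0$, and Lemma \ref{lem:hecke} finishes the proof.
\end{proof}

\subsection{A cycle in the nilradical}\label{s:nil}
Here we prove Proposition \ref{prop:nil}. The module $E$ is one of Kostant's summands of $H_q(\fn,V^*)$ \cite{Kos}. We construct it from a maximal torus on which $\theta_0$ acts nontrivially. This reduces (c) to a transversality statement, however the weights interlace.

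\begin{proof}[Proof of Proposition \ref{prop:nil}]
Put $x_i=e_i^++e_i^-$ and $y_i=e_i^+-e_i^-$, so that $\theta_0$ exchanges $x_i$ and $y_i$. Let $x_i',y_i'$ be the dual basis of $U'_\CC$, and let $f_1,\dots,f_n,f_1',\dots,f_n'$ be a symplectic basis of $\Lambda_0$. Together these vectors determine a Cartan subalgebra, which we identify with its dual using the coordinates attached to $x_i,y_i,f_l$. Define two of its elements by their eigenvalues:
$$
\begin{array}{c|ccc}
 & x_i & y_i & f_l\\ \hline
\xi & a_i+\frac12 & -a_i+\frac12 & n+1-l\\[2pt]
\eta & a_i & -a_i & 0
\end{array}
$$
By \eqref{eq:weights}, $\xi$ is regular and represents the infinitesimal character of $V\cong V^*$.

Let $\fu$ be the sum of the root spaces with $\alpha(\xi)<0$. It is the nilradical of a Borel subalgebra. Put $\fn_-=\fn\cap\fu$. The basis vectors with the most negative $\xi$-eigenvalues are, in order, $x_1',y_1,\dots,x_k',y_k$. So the line in $V^*\subset T_\mu^*$ killed by $\fu$ is spanned by
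$$
w=\bigotimes_{i=1}^k\big(x_1'\wedge y_1\wedge\dots\wedge x_i'\wedge y_i\big)^{\otimes(\mu_i-\mu_{i+1})}\,.
$$
Let $c$ be a generator of $\det(\fn_-)\otimes\CC w\subset\wedge^*\fn\otimes V^*$, and let $E$ be the $L$-module generated by $c$.

We first claim that
\begin{equation}\label{eq:transverse}
\fn=\fn_-\oplus\fn^{\theta_0}\,.
\end{equation}
To see this, we compare $\xi$ and $\eta$ on the roots of the three summands of \eqref{eq:n}, using \eqref{eq:gaps}.
\begin{itemize}
\item On $U_j\otimes U_l'$, we have $\alpha(\xi)=\alpha(\eta)=\pm a_i\pm a_{i'}$ with $i\ne i'$. This is nonzero.
\item On $U\otimes\Lambda_0$, we have $|\alpha(\eta)|\ge n+\frac32$, while $|\alpha(\xi)-\alpha(\eta)|\le n+\frac12$.
\item On $\Sym^2U$, we have $\alpha(\xi)=\alpha(\eta)+1$. Here $\alpha(\eta)=0$ for the root vectors $x_iy_i$, and $|\alpha(\eta)|\ge2$ for all others.
\end{itemize}
So $\fn_-$ is exactly the sum of the negative eigenspaces of $\eta$ on $\fn$, and the kernel of $\eta$ on $\fn$ is spanned by the $x_iy_i$. Now $\theta_0$ preserves $\fn$, sends $\eta$ to $-\eta$, and fixes each $x_iy_i$. Hence
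$$
\fn=\fn_-\oplus\theta_0(\fn_-)\oplus\langle x_1y_1,\dots,x_ky_k\rangle\,,
$$
and \eqref{eq:transverse} follows. In particular, $\dim\fn_-=q$.

The subalgebra $\fn_-$ is nilpotent and kills $w$, so $c$ is a cycle. The boundary operator commutes with $L$, and this proves (a).

Let $\fl=\operatorname{Lie}(L_\CC)$. The algebra $\fl\cap\fu$ acts nilpotently on $\fn_-$ and kills $w$, so it kills $c$. Thus $E$ is irreducible, with highest weight vector $c$. Write $\rho(\cdot)$ for a half-sum of roots. The weight of $w$ is $-\xi-\rho(\fu)$, because $-\xi$ is dominant for $\fu$. The roots of $\fu$ outside $\fl$ are those of $\fn_-$ and the negatives of those of $\fn/\fn_-$. So the weight of $\det(\fn_-)$ is
$$
\rho(\fu)-\rho(\fl\cap\fu)+\rho(\fn)\,.
$$
Adding the two weights, we see that $E$ has infinitesimal character $\rho(\fn)-\xi$. On $\Sp(\Lambda_0)$, this is the infinitesimal character of the trivial representation. On $\GL(U_j)$, it consists of the numbers $\rho_j-\frac12\pm a_i$ with $i\in I_j$. This proves (b).

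Let $\ell$ be the restriction of $\nu\otimes v_{\theta_0}$ to $E$. By \eqref{eq:transverse}, $\nu$ is nonzero on $\det(\fn_-)$. We also have
$$
\omega_{\theta_0}(x_i',y_{i'})=\tfrac12\,\omega(x_i',x_{i'})=\pm\tfrac12\delta_{ii'}\,,\qquad\omega_{\theta_0}(x_i',x_{i'}')=\omega_{\theta_0}(y_i,y_{i'})=0\,.
$$
So $\omega_{\theta_0}$ is nondegenerate on $\langle x_1',y_1,\dots,x_i',y_i\rangle$ for each $i$, which gives $\langle v_{\theta_0},w\rangle\ne0$. Therefore $\ell(c)\ne0$.

It remains to identify $\ell$. For $\gamma\in L^{\theta_0}$ and $e\in E$, we have $\ell(\gamma e)=\det(\gamma\mid\fn/\fn^{\theta_0})\,\ell(e)$. With superscripts denoting eigenspaces of $\theta_0$, the quotient $\fn/\fn^{\theta_0}$ is the complexification of
$$
\bigoplus_{j<l}\big(U_j^+\otimes U_l'^-\oplus U_j^-\otimes U_l'^+\big)\ \oplus\ (U^+\otimes U^-)\ \oplus\ (U^+\otimes\Lambda_0^-)\ \oplus\ (U^-\otimes\Lambda_0^+)\,.
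$$
Take $\gamma=(\gamma_+,\gamma_-)\in\GL(U_j^+)\times\GL(U_j^-)$. The first two terms contribute a power of $\det\gamma_+\det\gamma_-$, since $U_l^+$ and $U_l^-$ have the same rank for every $l$. The last two contribute $(\det\gamma_+)^{2(g-h-k)}(\det\gamma_-)^{2(h-k)}$. The determinant is therefore
$$
(\det\gamma)^{b}\Big(\frac{\det\gamma_+}{\det\gamma_-}\Big)^{g-2h}
$$
for some integer $b$. Taking $\gamma$ scalar and using $\ell\ne0$ gives $b=\rho_j-\frac12$. Now (c) follows from Theorem \ref{thm:FJ}(a).
\end{proof}

\subsection{Product loci near the boundary}\label{s:boundary}
Here we prove Proposition \ref{prop:boundary}. We first determine which splittings reach the face of $P$.

\begin{lemma}\label{lem:short}
Let $C\subset X$ be compact. If $R$ is large enough, then every element of $\Gamma$ that fixes a point $u\cdot x_s$, with $u\in N(\RR)$, $x\in C$ and $s=(R^{-r},\dots,R^{-1})$, belongs to $P$.
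\end{lemma}

\begin{proof}
Write the flag
$$
W_1\subset\dots\subset W_r\subset W_r^\perp\subset\dots\subset W_1^\perp\subset\Lambda
$$
as $F_{-r}\subset\dots\subset F_r$, and put $F_{-r-1}=0$. The norm induced by $u\cdot x_s$ on $F_d/F_{d-1}$ does not depend on $u$. It is $R^d$ times a norm in a compact set determined by $C$. Hence there is $c_1>0$, depending only on $C$, such that every vector of $\Lambda\smallsetminus F_d$ has length at least $c_1R^{d+1}$.

By induction on $d$, every point of $F_d\otimes\RR$ lies within distance $O(R^d)$ of $F_d$. It follows that a fixed basis of $F_d/F_{d-1}$ lifts to vectors of length $O(R^d)$. So there is $c_2$, depending only on $C$, such that $F_d$ is generated by vectors of length at most $c_2R^d$.

For $R>c_2/c_1$, the lattice $F_d$ is therefore the span of all vectors in $\Lambda$ of length at most $c_2R^d$. Every isometry of $\Lambda$ preserves it.
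\end{proof}

If a splitting $\theta$ lies in $P$, it acts on $W_j/W_{j-1}$ with eigenspaces of some ranks $p_j$ and $2m_j-p_j$, for the eigenvalues $1$ and $-1$. We call $(p_1,\dots,p_r)$ the \emph{type} of $\theta$. The type of $\theta_0$ is $(m_1,\dots,m_r)$.

\begin{lemma}\label{lem:orbits}
The splittings of rank $h$ in $P$ of a given type, if there are any, form a single $\Gamma_P$-conjugacy class. This class meets $L(\ZZ)$.
\end{lemma}

\begin{proof}
Let $\theta\in P$ be a splitting. If $y=y^++y^-$ lies in $W_j$, then so do $2y^\pm=y\pm\theta y$. Since $W_j$ is primitive, we get $W_j=W_j^+\oplus W_j^-$. The $W_\bullet^\pm$ are primitive isotropic flags in the unimodular symplectic lattices $\Lambda^\pm$, so they admit adapted symplectic bases. Combining these gives a symplectic basis of $\Lambda$ that is adapted to $W_\bullet$ and diagonalizes $\theta$.

Thus $\theta$ is conjugate under $P(\ZZ)$ to a diagonal element of $L(\ZZ)$ that depends only on its type. We may change the sign of a basis vector together with its dual. So the conjugating element can be chosen with determinant $1$ on every $W_j/W_{j-1}$, that is, in $\Gamma_P$.
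\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:boundary}]
We test against $\beta=\beta_1\wedge\dots\wedge\beta_r\wedge\beta_0$. Here $\beta_j$ is an $E_{\tau_j}$-valued form of degree $m_j^2+m_j-1$ on $B_{m_j}$, and $\beta_0$ is a form on $\Ac_n$. All of them are closed and compactly supported. Choose a compact set $C\subset X$ whose image in $B$ is a neighborhood of the support of $\beta$, and take $R$ as in Lemma \ref{lem:short}.

Near the support of $\widetilde\beta$, the map $\iota_R$ then meets only the loci $\fH_g^\theta$ with $\theta\in P$. In the coordinates \eqref{eq:horo}, such a locus is $(N(\RR)\times X)^\theta\times\RR_{>0}^r$. So $\iota_R$ is transverse to it, and
\begin{equation}\label{eq:sum}
\int_Y\iota_R^*\mathsf P_{h,\mu}\wedge\widetilde\beta=\sum_\theta\int_{Y_\theta}\langle v_\theta,\widetilde\beta\rangle\,,\qquad Y_\theta=\Gamma_P^\theta\backslash\big(N(\RR)\times X\big)^\theta\,.
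\end{equation}
The sum runs over the $\Gamma_P$-conjugacy classes of splittings of rank $h$ in $P$. Each $Y_\theta$ is oriented by the orientation of $Y$ and the complex structure on its normal bundle.

By Lemma \ref{lem:orbits}, there is at most one term for each type, and we may take $\theta\in L(\ZZ)$. Then
$$
\big(N(\RR)\times X\big)^\theta=N^\theta(\RR)\times X_{2m_1}^\theta\times\dots\times X_{2m_r}^\theta\times\fH_n^\theta\,,
$$
and $X_{2m_j}^\theta$ has codimension $p_j(2m_j-p_j)$ in $X_{2m_j}$. The form $\widetilde\beta$ has degree exactly $\dim X_{2m_j}-m_j^2$ along the factor $X_{2m_j}$. So the integral over $Y_\theta$ vanishes unless
$$
p_j(2m_j-p_j)=m_j^2\quad\text{for all }j\,,
$$
which forces $p_j=m_j$. Only the term of $\theta_0$ remains in \eqref{eq:sum}.

The vector $v_{\theta_0}$ is fixed by $N^{\theta_0}$. Hence $\langle v_{\theta_0},\widetilde\beta\rangle$ is invariant under $N^{\theta_0}(\RR)$. Its integral along $N^{\theta_0}(\ZZ)\backslash N^{\theta_0}(\RR)$ is thus a nonzero constant times its contraction with a generator of $\det\fn^{\theta_0}$. By the definitions of $\widetilde\beta$ and $\nu$, this is a nonzero constant times $(\nu\otimes v_{\theta_0})(\beta)$.

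The base of $Y_{\theta_0}$ is finitely covered by $Z_{m_1}\times\dots\times Z_{m_r}\times\Ac_{h-k}\times\Ac_{g-h-k}$. Applying Proposition \ref{prop:nil}(c), we obtain
$$
\int_B\res(\mathsf P_{h,\mu})\wedge\beta=\kappa\cdot\prod_{j=1}^r\int_{Z_{m_j}}\ell_{\tau_j,t}(\beta_j)\cdot\int_{\Ac_{h-k}\times\Ac_{g-h-k}}\beta_0\,,
$$
where $\kappa\ne0$ does not depend on $\beta$. The proposition follows by Poincar\'e duality on $B$.
\end{proof}

\section{Arthur parameters}\label{sec:arthur}

Let $\Ac_g^{\mathrm{Sat}}$ be the Satake compactification. By the decomposition theorem, restriction to the interior is a Hecke-equivariant surjection
\begin{equation}\label{eq:IH}
IH^i(\Ac_g^{\mathrm{Sat}},V_\mu)\longrightarrow H^i_{\pure}(\Ac_g,V_\mu)\,.
\end{equation}
The source of this map is described by Arthur's classification \cite{Art}. We use the description in the form given by Ta\"ibi in the appendix to \cite{HT}; see also \cite[\S2]{CPT}.

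\begin{theorem}[Arthur, Ta\"ibi]\label{thm:arthur}
The $\Hc_g$-module $IH^*(\Ac_g^{\mathrm{Sat}},V_\mu)$ is semisimple. Each character occurring in it comes from a unique parameter $\bigoplus_j\pi_j[d_j]$, where $\pi_j$ is a self-dual cuspidal representation of $\operatorname{PGL}_{n_j}$ and $\sum n_jd_j=2g+1$. Its eigenspace is isomorphic, as a graded vector space, to $\bigotimes_jS_j$. Here $S_j$ is the spin representation of $\mathfrak{so}_{n_jd_j}$ if $n_jd_j$ is odd, and one of the two half-spin representations otherwise. The cohomological degree is $g(g+1)/2$ plus the $\mathfrak{sl}_2$-weight, where $\mathfrak{sl}_2$ acts on $\CC^{n_jd_j}$ as $n_j$ copies of its irreducible representation of dimension $d_j$.
\end{theorem}

\begin{lemma}\label{lem:line}
If $\psi\in\Psi_{g,h}(\mu)$, then $\dim H^{2h(g-h)}_{\pure}(\Ac_g,V_\mu)_\psi\le1$.
\end{lemma}

\begin{proof}
Put $n=g-2h$, and let $m_j$ be the rank of $\tau_j$. For the summand $[2n+1]$, the $\mathfrak{sl}_2$-weights of the spin representation are the sums $\pm1\pm2\pm\dots\pm n$. The smallest is $-n(n+1)/2$, and it occurs once.

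For the summand $\tau_j[2]$, the weights of the two half-spin representations together are the sums of $2m_j$ terms $\pm\frac12$. The smallest is $-m_j$, and it also occurs once.

Whichever half-spin representations appear in Theorem \ref{thm:arthur}, the $\psi$-eigenspace thus has dimension at most one in degree
$$
\frac{g(g+1)}2-\frac{n(n+1)}2-h=2h(g-h)\,.
$$
Now apply \eqref{eq:IH}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:coeff}]
The values $L(g-2h+\frac12,\tau_j)$ are nonzero, by absolute convergence if $2h<g$ and by hypothesis if $2h=g$. Theorem \ref{thm:nonvanishing} with $k=h$ gives $(\mathsf P_{h,\mu})_\psi\ne0$. By Lemma \ref{lem:algebraic}, this class is pure and is a combination of cycles of the required kind. By Lemma \ref{lem:line}, it spans $H^{2h(g-h)}_{\pure}(\Ac_g,V_\mu)_\psi$. Theorem \ref{thm:main} is the case $\mu=0$.
\end{proof}

\section{Geometric applications}\label{sec:geometry}

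\begin{proof}[Proof of Corollary \ref{cor:GGI}]
For $g\ge3$, Theorem \ref{thm:products} gives
$$
\dim\NL_{g,1}\ge1+\dim\SMod_{2g}=\dim\Mod_{2g}\,.
$$
For $g=2$ the same bound follows from Lemma \ref{lem:taut}, since $\SMod_4=0$. The modularity theorem of \cite{GGI} gives $\dim(\NL_{g,1}+\CC\lambda_{g-1})\le\dim\Mod_{2g}$. So equality holds, and $\lambda_{g-1}\in\NL_{g,1}$. In particular, it makes no difference that \cite{GGI} includes $\lambda_{g-1}$ among the generators.

The quotient of $H^{2g-2}_{\pure}(\Ac_g)$ by the tautological classes has dimension at most $\dim\SMod_{2g}$. This follows from \cite{HT,CPT}, as recalled in \cite[\S1.2]{GGI}. The classes $[\Ac_1\times\Ac_{g-1}]_\psi$ with $\psi\in\Psi_{g,1}$ are nonzero and belong to distinct characters, none of which is $[2g+1]$. They therefore form a basis of the quotient.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nontaut}]
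For these $g$ we have $\SMod_{2g}\ne0$, so there is some $\psi\in\Psi_{g,1}$. The $\psi$-component of a tautological class is zero. That of $[\Ac_h\times\Ac_{g-h}]$ is not, by Theorem \ref{thm:products}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lambda}]
Multiplication by $\lambda_i$ commutes with $\Hc_g$, so we may fix $k$ and $\psi$. The case $k=0$ is Lemma \ref{lem:taut}. For $k\ge1$, we use the notation of \S\ref{sec:proof} with $h=k$ and $\mu=0$.

The dual of the Hodge bundle has fiber $(\Lambda_\RR,J)$. Over $Y$, it contains the subbundle $U_\RR\oplus JU_\RR\cong U_\CC$, which is flat. The orthogonal complement of this subbundle maps isomorphically to $U_\RR^\perp/U_\RR$, and is the pullback of $\EE_n^\vee$ from $\Ac_n$. Flat bundles have trivial complex Chern classes, so $\iota_R^*\lambda_i$ is the pullback of $\lambda_i\in H^*(\Ac_n)$.

Let $Q$ be a nontrivial linear combination of square-free monomials in $\lambda_1,\dots,\lambda_{n-1}$. By Proposition \ref{prop:boundary}, the K\"unneth component of $\res(Q\cdot[\Ac_k\times\Ac_{g-k}])$ of degree $m_j^2$ on each $B_{m_j}$ is a nonzero multiple of
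$$
\mathsf M_{\tau_1,n}\otimes\dots\otimes\mathsf M_{\tau_r,n}\otimes Q\,.
$$
Since $n\ge1$, Theorem \ref{thm:FJ} and Lemma \ref{lem:taut} show that its $\sigma$-component is nonzero. By Lemma \ref{lem:hecke}, we conclude that $Q\cdot[\Ac_k\times\Ac_{g-k}]_\psi\ne0$.
\end{proof}

\end{document}
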